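\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{observation}{Observation}
\newtheorem{definition}{Definition}
\newcommand{\tw}{\mathsf{tw}}
\newcommand{\dem}{\mathsf{dem}}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathbb E}

\title{Tight Flow-Cut Gaps for Structured Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The directed flow-cut gap is the integrality gap of the LP relaxation of Directed Non-Bipartite Sparsest Cut. An and Filtser recently bounded it by $O(\tw\log n)$ on $n$-vertex digraphs of treewidth $\tw$. No better dependence on $n$ was known even for bounded pathwidth, where the undirected gap is a constant.

We determine the dependence on $n$ for both parameters. Our main result is that digraphs of bounded pathwidth have flow-cut gap $O(\log\log n)$, an exponential improvement. This is tight already for acyclic digraphs of pathwidth three. In contrast, we show that digraphs of treewidth two can have gap $\Omega(\log n)$, so the bound of An and Filtser is optimal for every fixed treewidth at least two.

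These results extend to a dichotomy. Over the subdivisions of a minor-closed family, the gap is $O(\log\log n)$ if the 2-connected members of the family have bounded pathwidth, and it is $\Omega(\sqrt{\log n/\log\log n})$ otherwise.
\end{abstract}

\section{Introduction}
The multicommodity flow-cut gap measures how well cuts certify that a set of demands cannot be routed. It also governs the quality of LP-based algorithms for sparsest cut. We study it in directed graphs with arbitrary demands.

\begin{definition}[Directed flow-cut gap]
An instance consists of a digraph $G=(V,E)$, capacities $c(e)\ge0$, and pairs $(s_i,t_i)$ with demands $\dem(i)>0$ for $i\in[\ell]$, where $t_i$ is reachable from $s_i$. A \emph{cut} $S\subseteq E$ \emph{separates} $(s,t)$ if $G\setminus S$ has no $s$-$t$ path. Its \emph{sparsity} is $c(S)/\dem(S)$, where $\dem(S)$ is the total demand that it separates. The \emph{flow-cut gap} is the minimum sparsity divided by
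\[
\mathsf{LP}=\min_{w\colon E\to\mathbb R_{\ge0}}\ \frac{\sum_e c(e)w(e)}{\sum_i\dem(i)\,d_w(s_i,t_i)},
\]
where $d_w$ is the shortest path distance under the lengths $w$. By duality, $\mathsf{LP}$ is the value of the maximum concurrent flow.
\end{definition}

In undirected graphs, structure makes the gap constant. Gupta, Newman, Rabinovich and Sinclair~\cite{GNRS04} proved this for series-parallel graphs and conjectured it for every proper minor-closed family. Lee and Sidiropoulos~\cite{LS13} proved it for bounded pathwidth, and a recent preprint~\cite{OAI26} announces it for bounded treewidth.

In general digraphs the gap is polynomial in $n$~\cite{CK09}; see~\cite{BS26} for recent upper bounds. Salmasi, Sidiropoulos and Sridhar~\cite{SSS19} asked whether it is constant on minor-free digraphs. They proved this for trees and cycles. For series-parallel digraphs and digraphs of bounded pathwidth, they proved it when the demands are uniform.

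For arbitrary demands, the bounds on larger families come from \emph{quasipartitions}. These are random cuts that separate all pairs at distance more than $\Delta$, while cutting each edge $e$ with probability at most $\beta w(e)/\Delta$. M\'emoli, Sidiropoulos and Sridhar~\cite{MSS18} showed that summing quasipartitions over the scales $\Delta$ bounds the gap by $O(\beta\log n)$. This gives $O(\tw\log^2n)$ for treewidth $\tw$~\cite{MSS18}, $O(\log^3n)$ for planar digraphs~\cite{KS21}, and $2^{O(k^2)}\log n$ for pathwidth $k$~\cite{SSS19}. An and Filtser~\cite{AF26} analyzed all scales together and obtained $O(\tw\log n)$.

For treewidth two and for bounded pathwidth, $\beta$ is a constant~\cite{SSS19}. The remaining factor $\log n$ is thus entirely the price of combining the scales, and the question is how much of it is real. Our main result is that for bounded pathwidth almost none of it is.

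\begin{theorem}\label{thm:upper}
There is a function $f$ such that every instance with $\ell$ pairs on an $n$-vertex digraph of pathwidth $k$ has flow-cut gap at most $f(k)\cdot\log\log(\min\{n,\ell\}+3)$.
\end{theorem}

The double logarithm is the correct answer.

\begin{theorem}\label{thm:pw}
There are $n$-vertex acyclic digraphs of pathwidth at most three with flow-cut gap $\Omega(\log\log n)$.
\end{theorem}

Once the decomposition is allowed to branch, the picture changes. An \emph{apex-forest} is a graph that becomes a forest after deleting one vertex. Both families in the next theorem have treewidth at most two.

\begin{theorem}\label{thm:tw}
There are $n$-vertex instances with flow-cut gap
\begin{itemize}\setlength{\itemsep}{0pt}
\item[(a)] $\Omega(\log n)$, whose underlying graph is a subdivision of an outerplanar graph, and
\item[(b)] $\Omega(\sqrt{\log n/\log\log n})$, whose underlying graph is an apex-forest.
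\end{itemize}
\end{theorem}

Hence the bound of~\cite{AF26} is tight for every fixed $\tw\ge2$. Theorems~\ref{thm:pw} and~\ref{thm:tw} also give a negative answer to the question of~\cite{SSS19} in both of the families for which that paper proved a constant uniform gap. Finally, up to subdivisions, we identify all minor-closed families on which the gap is $O(\log\log n)$.

\begin{theorem}\label{thm:dich}
Let $\mathcal F$ be a minor-closed family. Let $\gamma(n)$ be the worst flow-cut gap of a digraph with at most $n$ vertices whose underlying graph is a subdivision of a member of $\mathcal F$. If the 2-connected members of $\mathcal F$ have bounded pathwidth, then $\gamma(n)=O(\log\log n)$. Otherwise $\gamma(n)=\Omega(\sqrt{\log n/\log\log n})$.
\end{theorem}

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Graph family}&\textbf{Undirected}&\textbf{Directed, previous}&\textbf{Directed, new}\\\hline
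Trees, cycles&$O(1)$&$O(1)$~\cite{SSS19}&\\\hline
Fixed pathwidth $\ge3$&$O(1)$~\cite{LS13}&$O(\log n)$~\cite{SSS19,AF26}&$\Theta(\log\log n)$\\\hline
Series-parallel&$O(1)$~\cite{GNRS04}&$O(\log n)$~\cite{SSS19,AF26}&$\Theta(\log n)$\\\hline
Fixed treewidth $\ge2$&$O(1)$~\cite{OAI26}&$O(\log n)$~\cite{AF26}&$\Theta(\log n)$\\\hline
\end{tabular}
\caption{The flow-cut gap with arbitrary demands.}
\end{table}

\paragraph{Remark.}
Our $f(k)$ is triply exponential in $k$, so Theorem~\ref{thm:upper} improves on $O(k\log n)$ only when $n$ is large in terms of $k$. We do not determine the best $f$. We also leave open whether the gap is bounded for pathwidth two, and for outerplanar graphs without subdivisions.

\section{Preliminaries}
Logarithms are in base two. The pathwidth, treewidth and blocks of a digraph are those of its underlying undirected graph. A \emph{path decomposition} of width $k$ is a sequence of bags of at most $k+1$ vertices, such that each vertex lies in a nonempty interval of bags and each edge has both ends in some bag.

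\paragraph{Cut systems.}
Fix lengths $w$. A \emph{cut system} assigns a weight $\mu(S)\ge0$ to each cut $S$. The \emph{load} of an edge is the total weight of the cuts containing it. The system has \emph{distortion} $\beta$ for a set of pairs if every edge $e$ has load at most $\beta w(e)$, and every pair $(s,t)$ of the set is separated by cuts of total weight at least $d_w(s,t)$. Up to scaling, this is an embedding into a convex combination of $0$-$1$ quasimetrics, as in~\cite{CMM06,MSS18}. A random multiset of cuts defines a cut system by taking expected multiplicities.

\begin{observation}\label{obs:gap}
If every $w$ admits a cut system of distortion $\beta$ for the demand pairs, then the flow-cut gap is at most $\beta$.
\end{observation}
\begin{proof}
For an optimal $w$, some cut has sparsity at most $\sum_S\mu(S)c(S)/\sum_S\mu(S)\dem(S)\le\beta\cdot\mathsf{LP}$.
\end{proof}

\paragraph{Level cuts.}
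Let $\varphi\colon V\to[0,\infty]$ satisfy $\varphi(v)\le\varphi(u)+w(uv)$ for every edge $uv$. We write
\[
\delta_r(\varphi)=\{uv\in E:\varphi(u)\le r<\varphi(v)\}.
\]
If a path avoids $\delta_r(\varphi)$ and its first vertex has $\varphi\le r$, then so do all its vertices. Suppose that all lengths are $0$ or $1$, and that $r$ and the finite values of $\varphi$ are integers. Then $\delta_r(\varphi)$ consists of unit edges, and each edge lies in $\delta_r(\varphi)$ for at most one $r$.

\paragraph{Words.}
A \emph{subword} is a subsequence, not necessarily contiguous. For a word $\pi$, let $\pi^{[q]}$ be the word obtained by replacing each letter with a \emph{run} of $q$ copies of it. For a finite set $\Sigma$ of integers, the Zimin word $Z(\Sigma)$ is empty if $\Sigma=\emptyset$. Otherwise
\[
Z(\Sigma)=Z(\Sigma\setminus\{j\})\;j\;Z(\Sigma\setminus\{j\}),\qquad j=\min\Sigma.
\]
It has length $2^{|\Sigma|}-1$.

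\section{Technical Overview}
\paragraph{Why the scales must share cuts.}
On a directed path with unit lengths, a quasipartition at scale $\Delta$ cuts every $\Delta$-th edge. Each of the $\log n$ scales then puts constant load on every edge. The right solution is to cut one edge at a time, so that the same cuts serve all scales. In bounded pathwidth, a pair can be joined by several parallel routes that must be cut \emph{simultaneously}. The difficulty is to coordinate the routes while still reusing the cuts.

\paragraph{Rails and hubs.}
We first reduce to a layered acyclic digraph with $K$ vertices per layer, where $K$ depends only on $k$. We partition it into $K$ paths, called \emph{rails}, by repeatedly removing a shortest path. This follows the shortest path decompositions of~\cite{AFGN22} and the quasipartitions of~\cite{SSS19}. Listing the unit edges in order, each labeled by its rail, gives a word over $K$ letters.

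Fix a scale $\Delta$ and a window of layers. Call a rail a \emph{hub} if it has length $O(\Delta)$ in the window. Long routes that touch a hub can be cut by auxiliary sets in which each edge is active at only $O(1)$ scales. Routes that avoid the hubs are blocked by a \emph{bounded} number of level cuts of the other rails, provided that these occur in the order of a Zimin word.

\paragraph{One family for all scales.}
We build one family of such bounded tuples by last-in-first-out matching, using every position $O(1)$ times. We then show that it contains $\Delta$ suitable tuples for every window and every scale $\Delta$. The proof factorizes a window according to which letters are frequent, in the spirit of the arch factorizations used for subword problems~\cite{Sim75,Heb91}.

\paragraph{Where $\log\log n$ comes from.}
It remains to join the tuples with the auxiliary sets. Let $B=O(\log n)$ be the number of scales. If a window contains $B$ disjoint supplies of tuples, we can afford a separate solution for its scale that uses only every $B$-th supply. This costs $O(1/B)$ per scale. Shorter windows are covered by $O(\log B)$ levels of a dyadic hierarchy, as in range query structures~\cite{AS87}. Theorem~\ref{thm:pw} shows that this trade-off is forced.

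A route may also leave its window and come back. Distant windows can then depend on the same edge, so their cuts have to be merged. Each layer sees only $O(K)$ distances to the two ends of the digraph, and we merge tuples only at the scales of these distances.

\section{The Flow-Cut Gap of Bounded-Pathwidth Digraphs}
In this section we prove Theorem~\ref{thm:upper}. Most of the work takes place in the following digraphs.

\begin{definition}[Register digraph]
A \emph{register digraph} has layers $0,\dots,m$, each of which is a copy of a set of $K$ \emph{registers}. \emph{Step} $y$ consists of the edges from layer $y-1$ to layer $y$. It contains an edge $i\to i$ for every register $i$, and is of one of two types.
\begin{itemize}\setlength{\itemsep}{0pt}
\item A \emph{mark}: one of these edges has length $1$ and the others have length $0$.
\item A \emph{mix} of two registers $i,j$: the edges $i\to j$ and $j\to i$ are also present, and all lengths are $0$.
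\end{itemize}
A vertex $o$ of layer $0$ and a vertex $o'$ of layer $m$ are distinguished.
\end{definition}

A \emph{window} $[a,b]$ consists of the layers $a,\dots,b$ and the steps $a+1,\dots,b$. A cut $S$ \emph{controls} $[a,b]$ \emph{within} $\lambda$ if the following holds. Whenever a path avoiding $S$ goes from $o$ to layer $a$, from layer $a$ to layer $b$, or from layer $b$ to $o'$, the distance from its first vertex to its last vertex is at most $\lambda$. Distances are always measured before removing $S$.

Let $W$ be the least power of two greater than $m$. A \emph{scale} is a power of two in $[1,W]$.

\begin{lemma}\label{lem:key}
For every $K$ there is $C=2^{2^{O(K^2)}}$ with the following property. Every register digraph with $K$ registers and $m\ge4$ steps has a random multiset of cuts, made of unit edges, such that
\begin{enumerate}\setlength{\itemsep}{0pt}
\item every edge lies in at most $C\log\log m$ of the cuts in expectation, and
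\item for every window $I$ and scale $\Delta$, in expectation at least $\Delta/2$ of the cuts control $I$ within $C\Delta$.
\end{enumerate}
\end{lemma}

We first derive Theorem~\ref{thm:upper} from this lemma. The lemma itself is proved in Sections~\ref{sec:rails}--\ref{sec:analysis}.

\subsection{Reduction to register digraphs}
\begin{lemma}\label{lem:system}
Every digraph $G$ of pathwidth $k$ on at most $n$ vertices, $n\ge4$, with arbitrary lengths $w$, has a cut system of distortion $2^{2^{2^{O(k)}}}\log\log n$ for all pairs at finite distance.
\end{lemma}
\begin{proof}
We discard loops. Among parallel edges we keep a shortest one, and cut the others whenever it is cut.

\emph{Bounded lengths.} As in~\cite{MSS18}, we first truncate the lengths. For $i\in\mathbb Z$ let $w_i(e)=\min\{\lfloor w(e)/n^i\rfloor,n^3\}$. If $d_w(s,t)\in[n^{i+2},n^{i+3})$, then $d_{w_i}(s,t)\ge d_w(s,t)/(2n^i)$, since rounding loses at most $n$ along a simple path. Also $\sum_in^iw_i(e)\le5w(e)$. We may therefore add up cut systems for the relevant $w_i$, with weights $2n^i$, and lose only a factor of $10$. So assume that the lengths are integers in $[0,n^3]$, and put $M=1+\sum_ew(e)$.

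\emph{A layered digraph.} Refine the path decomposition to bags $X_0=\emptyset,X_1,\dots,X_q=\emptyset$. Each step introduces a vertex, forgets a vertex, or keeps the bag and processes an edge inside it. Each vertex is introduced and forgotten once, and each edge is processed once.

We define a layered digraph $D_0$. Its layer $i$ consists of the \emph{states} $\sigma\in\{-1,0,1\}^{X_i}$, which record in-degree minus out-degree in a partial edge set. A layer has at most $N=3^{k+1}$ states. The edges are as follows.
\begin{itemize}\setlength{\itemsep}{0pt}
\item Introducing $v$ extends $\sigma$ by $\sigma(v)=0$, at length $0$.
\item Forgetting $v$ restricts $\sigma$, at length $0$. This edge exists only if $\sigma(v)=0$.
\item Processing $e=uv$ gives $\sigma\to\sigma$ of length $0$. If $\sigma-\mathbf 1_u+\mathbf 1_v$ is a state, it also gives $\sigma\to\sigma-\mathbf 1_u+\mathbf 1_v$, of length $w(e)$ and \emph{labeled} $e$.
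\end{itemize}
Let $o$ and $o'$ be the only states of the first and the last layer.

Fix $s\ne t$ and put $\epsilon(s)=-1$, $\epsilon(t)=1$. Write $\{s,t\}=\{u,u'\}$, where $u$ is forgotten first. Let $a$ and $b$ be the layers just before $u$ and $u'$ are forgotten. A \emph{trace} is a triple of paths in $D_0$ of the form
\[
o\rightsquigarrow\sigma,\qquad \sigma-\epsilon(u)\mathbf 1_u\rightsquigarrow\sigma',\qquad \sigma'-\epsilon(u')\mathbf 1_{u'}\rightsquigarrow o',
\]
with $\sigma$ in layer $a$ and $\sigma'$ in layer $b$. A simple $s$-$t$ path in $G$ gives a trace whose labels are exactly its edges. Conversely, the labels of any trace form an edge set with imbalance $-1$ at $s$, $+1$ at $t$, and $0$ elsewhere. Such a set contains an $s$-$t$ path. Hence
\begin{equation}\label{eq:trace}
\text{every trace has total length at least }d_w(s,t).
\end{equation}

\emph{Registers.} We simulate $D_0$ by a register digraph $D$ with $K=2N+1$ registers. There are two banks of $N$ registers, which hold the states of the even and of the odd layers, and a scratch register $z$. To \emph{erase} a register is to apply $M$ consecutive marks to it.

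To simulate a step of $D_0$, first erase every register of the target bank. Then, for each edge $\sigma\to\sigma'$ of the step, of length $x$, do the following: erase $z$; mix $\sigma$ and $z$; apply $x$ marks to $z$, whose unit edges inherit the label of the edge; mix $z$ and $\sigma'$.

Every path of $D_0$ lifts to a path of $D$ whose unit edges all carry labels of the original path. Conversely, a path of length less than $M$ in $D$ is never in a register while that register is erased. If it joins the images of two states, it therefore follows exactly one edge of $D_0$ in each simulated step, and gives a path of the same length in $D_0$. The number of steps of $D$ satisfies $M\le m\le2^{O(k)}n^{O(1)}$. Each edge $e$ of $G$ labels at most $Nw(e)$ unit edges.

\emph{The cuts.} Apply Lemma~\ref{lem:key} to $D$, and replace each cut $S$ by its set $\tilde S$ of labels. The load of $e$ is at most $NC\log\log m\cdot w(e)$.

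Suppose that $3C<d_w(s,t)<\infty$, and let $\Delta$ be the largest scale with $3C\Delta<d_w(s,t)$. Let $S$ control the image of $[a,b]$ within $C\Delta$. If $G\setminus\tilde S$ had an $s$-$t$ path, the lift of the trace of a simple such path would avoid $S$. Each of its three paths could then be replaced by one of length at most $C\Delta<M$ with the same ends, contradicting~\eqref{eq:trace}. So $(s,t)$ is separated by weight at least $\Delta/2\ge d_w(s,t)/(12C)$.

For the pairs with $1\le d_w(s,t)\le3C$, add the cut of all edges of positive length, with weight $1$. Multiplying all weights by $12C$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The bound in terms of $n$ follows from Lemma~\ref{lem:system} and Observation~\ref{obs:gap}.

For the bound in terms of $\ell$, select one bag for each terminal, and assign each edge to a bag containing its ends. The selected bags split the edges into consecutive segments $E_0,\dots,E_p$, with $p\le2\ell$. Let $Y_j$ be the union of the one or two selected bags that delimit $E_j$. Define a digraph $G'$ on $\bigcup_jY_j$. For every $j$ and all $u,v\in Y_j$, it has an edge $uv$ whose length is the distance $d_j(u,v)$ in $(V,E_j)$, whenever this is finite. Then $G'$ has at most $2\ell(k+1)$ vertices and pathwidth at most $2k+1$. Every path between terminals of $G$ splits into subpaths, each inside one $E_j$ and with both ends in $Y_j$. Thus the terminal distances in $G$ and $G'$ agree.

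Take the cut system of Lemma~\ref{lem:system} for $G'$. In each cut, replace an edge $uv$ of segment $j$ by the level cut $\delta_r(d_j(u,\cdot))\subseteq E_j$, with $r$ uniform in $[0,d_j(u,v))$. Separated terminal pairs remain separated. An edge $e\in E_j$ is in this level cut with probability at most $w(e)/d_j(u,v)$. So the distortion grows by a factor of at most $(2k+2)^2$.
\end{proof}

\subsection{Rails and hubs}\label{sec:rails}
From now on, $D$ is a register digraph with $K$ registers, and $d$ is its distance function.

Let $H_1=D$. For $j=1,\dots,K$, let the \emph{rail} $P_j$ be a shortest path in $H_j$ from layer $0$ to layer $m$, and let $H_{j+1}=H_j\setminus V(P_j)$. These paths exist because each step of $H_j$ is a disjoint union of copies of $K_{1,1}$ and $K_{2,2}$, a property preserved by deleting both ends of an edge. The rails partition the vertices, and each unit edge lies on a rail. The \emph{letter} of a mark is the index of this rail. In this way every window spells a word over $[K]$.

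Let $\varphi_j$ be the distance in $H_j$ from the first vertex of $P_j$. If step $y$ is the $(r+1)$-st mark with letter $j$, let $L_y$ be the level cut $\delta_r(\varphi_j)$ in $H_j$. Each edge lies in at most $K$ of the sets $L_y$. For a set $\tau$ of marks, put $L(\tau)=\bigcup_{y\in\tau}L_y$.

\begin{lemma}\label{lem:block}
Let $\tau$ be a set of marks in $[a,b]$ that spells $Z(\Sigma)$. Every path from layer $a$ to layer $b$ that avoids $L(\tau)$ meets a rail $P_i$ with $i\notin\Sigma$.
\end{lemma}
\begin{proof}
We use induction on $|\Sigma|$; the case $\Sigma=\emptyset$ is trivial. Suppose that the path meets only rails of $\Sigma$, and let $j=\min\Sigma$. Then the path lies in $H_j$. Let $y$ be the middle mark of $\tau$, which has letter $j$. Since $P_j$ is a shortest path and our path avoids $L_y$, it cannot meet $P_j$ both in $[a,y-1]$ and in $[y,b]$. In one of these two windows it meets only rails of $\Sigma\setminus\{j\}$. This contradicts the induction hypothesis.
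\end{proof}

The next lemma deals with paths that meet a short rail. Two features matter: the load is bounded over all $r$ together, and the conclusion respects the order of the layers.

\begin{lemma}\label{lem:hub}
Consider a layered digraph with at most $K$ vertices per layer and lengths in $\{0,1\}$, and a function $h$ from its vertices to $\mathbb Z_{\ge0}\cup\{\infty\}$. There are sets $A_r(h)$ of unit edges, $r=1,2,\dots$, with each edge in at most $2^K-1$ of them, such that the following holds. If $h(u)\le r$ and some $u$-$t$ path avoids $A_r(h)$, then some vertex $u'$, in the layer of $u$ or later, has $h(u')+d(u',t)\le4^Kr$.
\end{lemma}
\begin{proof}
We use induction on $K$; the case $K=0$ is vacuous. Let $g(v)=\min_x(h(x)+d(x,v))$, and delete the vertices with $g=\infty$, which are irrelevant. Every vertex is the end of a \emph{tight} path: one that starts at a vertex with $g=h$, and along which $g$ increases by exactly the edge lengths. Take a tight path ending in the last nonempty layer. Then take one ending in the last nonempty layer before the start of the previous path, and so on. The union $Q$ of these paths has exactly one vertex in every nonempty layer.

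On the digraph obtained by deleting $Q$, let $h_1$ be the restriction of $h$, and let $h_2(v)$ be the minimum of $g(q)+w(qv)$ over the edges $qv$ with $q\in Q$. Define
\[
A_r(h)=\delta_r(g)\cup A_r(h_1)\cup A_{2r}(h_2).
\]
Each edge is in at most $1+2(2^{K-1}-1)=2^K-1$ of these sets.

Consider a $u$-$t$ path as in the statement. All its vertices have $g\le r$. Put $c=4^{K-1}$, and let $\rho(v)$ be the minimum of $h(u')+d(u',v)$ over $u'$ in the layer of $u$ or later. If the path avoids $Q$, then $\rho(t)\le cr$ by induction. Otherwise, its first vertex $q_1$ in $Q$ has $\rho(q_1)\le(c+1)r$, by induction applied to the preceding subpath. We claim that
\[
\rho(q)\le(c+1)r+g(q)\quad\text{for every $q\in Q$ in the layer of $q_1$ or later.}
\]
Indeed, if $q$ and $q_1$ lie on the same tight path, then $d(q_1,q)\le g(q)$. If not, the tight path of $q$ starts after the layer of $q_1$, so $\rho(q)\le g(q)$.

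If $t\in Q$, we get $\rho(t)\le(c+2)r$. Otherwise let $v$ be the vertex that follows the last vertex of the path in $Q$. Then $h_2(v)\le r+1\le2r$. Induction for $h_2$ gives a vertex $q\in Q$, in the layer of $q_1$ or later, with $g(q)+d(q,t)\le2cr$. Hence $\rho(t)\le(3c+1)r$. In all cases $\rho(t)\le4cr$.
\end{proof}

For each rail, apply Lemma~\ref{lem:hub} with $h=0$ on the rail and $h=\infty$ elsewhere, both in $D$ and in its reverse. Let $A_r$ be the union of the resulting $2K$ sets. Each edge lies in $A_r$ for at most $K2^{K+1}$ values of $r$.

\begin{definition}
A set $\tau$ of marks \emph{$(p,\lambda)$-fits} a window $I$ if $I$ splits into at most $p$ consecutive windows $I_i$, with sets $\Sigma_i\subseteq[K]$, such that for every $i$:
\begin{itemize}\setlength{\itemsep}{0pt}
\item each letter outside $\Sigma_i$ occurs at most $\lambda$ times in $I_i$, and
\item the marks of $\tau$ in $I_i$ contain $Z(\Sigma_i)$ as a subword.
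\end{itemize}
\end{definition}

\begin{lemma}\label{lem:fit}
Suppose that $\tau$ $(p,\lambda)$-fits $[a,b]$. If a path from a vertex $x$ of layer $a$ to a vertex $x'$ of layer $b$ avoids $L(\tau)\cup A_r$, then $d(x,x')\le p(\lambda+2\cdot4^Kr)$.
\end{lemma}
\begin{proof}
By the triangle inequality we may assume $p=1$. By Lemma~\ref{lem:block}, the path has a vertex $u$ on a rail $P_j$ whose length in the window is at most $\lambda$. Lemma~\ref{lem:hub} gives $u'\in P_j$, no earlier than $u$, with $d(u',x')\le4^Kr$. In the reverse digraph it gives $u''\in P_j$, no later than $u$, with $d(x,u'')\le4^Kr$. Both vertices lie in the window, so $d(u'',u')\le\lambda$.
\end{proof}

\subsection{One family of tuples for all scales}
\begin{lemma}\label{lem:tuples}
There are $C_0=2^{2^{O(K^2)}}$ and a multiset $\T$ of sets of marks, called \emph{tuples}, each with a \emph{home} layer, such that:
\begin{enumerate}\setlength{\itemsep}{0pt}
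\item Each mark lies in at most $C_0$ tuples.
\item For every layer $x$ and scale $\Delta$ there is a subfamily $\T(x,\Delta)$ of at most $C_0\Delta$ tuples with the following property. For every window $I$ containing $x$, at least $\Delta$ of its tuples have their home in $I$ and $(C_0,C_0\Delta)$-fit $I$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\alpha=3\cdot2^K$, $p_0=\alpha^K$ and $F=6p_0^2$. A \emph{pattern} is a nonempty word over $[K]$ of length at most $\alpha p_0$.

\emph{The family.} For each pattern $\pi$ we define a family $\T_\pi$ of increasing sequences of marks that spell $\pi$. If $\pi$ is a single letter, take all marks with that letter. If $\pi=\pi'c$, scan the marks with letter $c$ from left to right. Among the members of $\T_{\pi'}$ that end before the current mark and have not been taken, the mark takes one that starts latest, if there is any. Appending the mark to it gives a member of $\T_\pi$.

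Call the $|\pi|$ positions of $\pi$ its \emph{roles}. By induction, each mark plays each role in at most one member of $\T_\pi$. Let $\T$ contain all members of all the $\T_\pi$, each with its home at the layer just after its first mark. For every layer $x$ and scale $\Delta$, also add $\Delta$ empty tuples with home $x$. Item~1 follows.

\begin{claim}\label{cl:lifo}
If $\pi^{[q]}$ is a subword of a window $I$, then $I$ contains $q$ members of $\T_\pi$.
\end{claim}
\begin{proof}[Proof of the claim]
This is clear for a single letter. For $\pi=\pi'c$, split $I$ into a window $I'$ containing $\pi'^{[q]}$, followed by a window $I''$ with $q$ marks $c$. By induction, $I'$ contains $q$ members of $\T_{\pi'}$. If every $c$ in $I''$ takes a member that starts in $I$, we are done. Otherwise, when some $c$ in $I''$ was scanned, those $q$ members had all been taken already. They were taken by marks in $I$, and we are again done.
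\end{proof}

\emph{The subfamilies.} Put the $\Delta$ empty tuples created for $(x,\Delta)$ in $\T(x,\Delta)$. Next consider every pattern $\pi$, every $q\in\{F^{i+1}\Delta/2:0\le i\le p_0\}$, and every split $\pi=\pi'\pi''$ into possibly empty words. Take the shortest window $[a',x]$ containing $\pi'^{[q]}$ and the shortest window $[x,b']$ containing $\pi''^{[q]}$. If both exist, use Claim~\ref{cl:lifo} to choose $q$ members of $\T_\pi$ inside $[a',b']$, and put them in $\T(x,\Delta)$. In total we choose at most $2^{2^{O(K^2)}}\Delta$ tuples.

Suppose that a window $I\ni x$ contains $\pi^{[2q]}$. The layer $x$ splits at most one run of this occurrence, and one of its two parts has at least $q$ marks. So $[a',b']\subseteq I$ for one of the splits of $\pi$. Therefore
\begin{equation}\label{eq:select}
\text{$\T(x,\Delta)$ contains $q$ members of $\T_\pi$ that lie in $I$.}
\end{equation}

\emph{Factorizing a window.} Fix $I\ni x$. Let $Y(\Sigma)$ be three consecutive copies of $Z(\Sigma)$; its length is less than $\alpha$. We maintain a threshold $\lambda$ and a splitting of $I$ into pieces. Each piece has an alphabet $\Sigma\subseteq[K]$, and each letter outside $\Sigma$ occurs at most $\lambda$ times in the piece. Initially $\lambda=\Delta$, and there is one piece, with alphabet $[K]$.

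Suppose that a piece with alphabet $\Sigma$ does not contain $Y(\Sigma)^{[F\lambda]}$. Match this word greedily from the left, and split the piece after each completed run. This gives fewer than $\alpha$ new pieces. In each of them, the letter that was being sought occurs at most $F\lambda$ times. Give that piece the alphabet $\Sigma$ without this letter, and replace $\lambda$ by $F\lambda$.

The splits form a tree of depth at most $K$ and arity less than $\alpha$. So the process stops after at most $p_0$ splits, with at most $p_0$ pieces and with $\lambda=F^i\Delta$ for some $i\le p_0$. Now, as long as two consecutive pieces have alphabets comparable by inclusion, merge them and keep the larger alphabet. We obtain pieces $I_1,\dots,I_p$ with alphabets $\Sigma_1,\dots,\Sigma_p$ such that
\begin{itemize}\setlength{\itemsep}{0pt}
\item each letter outside $\Sigma_j$ occurs at most $p_0\lambda$ times in $I_j$,
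\item $I_j$ contains $Y(\Sigma_j)^{[F\lambda]}$, and
\item $\Sigma_j$ and $\Sigma_{j+1}$ are incomparable.
\end{itemize}

\emph{Most tuples are aligned with the pieces.} If some $\Sigma_j$ is empty, then $p=1$ and the empty tuples $(1,p_0\lambda)$-fit $I$. Otherwise let $\pi=Y(\Sigma_1)\cdots Y(\Sigma_p)$ and $q=F\lambda/2=3p_0^2\lambda$. Consider the $q$ tuples given by~\eqref{eq:select}. Their homes are in $I$.

For each $j<p$ we designate two roles of $\pi$. The \emph{entry} role of $j+1$ is a position in the first third of $Y(\Sigma_{j+1})$ whose letter is outside $\Sigma_j$. The \emph{exit} role of $j$ is a position in the last third of $Y(\Sigma_j)$ whose letter is outside $\Sigma_{j+1}$. Discard a tuple if, for some $j$, its entry mark of $j+1$ lies in $I_j$ or its exit mark of $j$ lies in $I_{j+1}$. Since a mark plays a given role at most once, we discard at most $2p_0\cdot p_0\lambda$ tuples. At least $p_0^2\lambda\ge\Delta$ remain.

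In a remaining tuple, the entry mark of $j+1$ lies after $I_j$. This follows by induction on $j$: the mark is not in $I_j$, and for $j>1$ it comes after the entry mark of $j$, which lies after $I_{j-1}$. Symmetrically, the exit mark of $j$ lies before $I_{j+1}$. Hence the middle third of $Y(\Sigma_j)$ is placed inside $I_j$ for every $j$. So the tuple $(p_0,p_0\lambda)$-fits $I$, where $\lambda\le F^{p_0}\Delta$.
\end{proof}

\subsection{The construction}
Let $B$ be the number of scales, so $B=O(\log m)$, and put $U=K+1+\lceil\log B\rceil$. Let $g^-(v)=d(o,v)$ and $g^+(v)=d(v,o')$. Let $E_r$ be the union of $\delta_r(g^-)$ and of the level cut $\delta_r(g^+)$ in the reverse digraph. Each edge lies in $E_r$ for at most two integers $r$. Below, a \emph{random level of scale $\eta$} is a fresh uniformly random integer in $[\eta,2\eta)$.

\paragraph{Long and short windows.}
Fix a scale $\Delta$ and a nonempty $\Sigma\subseteq[K]$. Starting at layer $0$, greedily match copy after copy of $Z(\Sigma)^{[\Delta]}$. Each completed copy is a \emph{period}. The layers at which runs are completed are the \emph{stops} $x_1<\dots<x_N$. Put $x_i=0$ for $i\le0$ and $x_i=m$ for $i>N$.

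For a window $I$, let $\Sigma(I)$ be the set of letters that occur at least $\Delta$ times in $I$. If $\Sigma(I)\neq\emptyset$, then $I$ contains a stop of $\Sigma(I)$, because otherwise the letter being sought throughout $I$ would occur fewer than $\Delta$ times. We call $I$ \emph{long} at scale $\Delta$ if $\Sigma(I)=\emptyset$ or $I$ contains at least $2^U$ stops of $\Sigma(I)$. In the second case $I$ contains $B$ consecutive periods, as $2^U\ge2^K(B+1)$. All other windows are \emph{short}.

For $0\le u\le U$ and each multiple $i\in[N]$ of $2^u$, the window $[x_{i-2^u},x_{i+2^u}]$ is a \emph{zone} of scale $\Delta$, with \emph{anchor} $x_i$. The zones with the same $\Delta$, $\Sigma$, $u$ and parity of $i/2^u$ form a \emph{row}. The zones of a row have no steps in common. Each scale has at most $R=2^{K+1}(U+1)$ rows.

\begin{observation}\label{obs:zone}
Every window that is short at scale $\Delta$ lies in a zone of scale $\Delta$ and contains its anchor.
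\end{observation}
\begin{proof}
The indices of the stops of $\Sigma(I)$ in $I$ form a nonempty interval of fewer than $2^U$ integers. Take the largest $u\le U$ such that this interval contains a multiple $i$ of $2^u$. Neither $i-2^u$ nor $i+2^u$ is in the interval. This holds by the maximality of $u$ if $u<U$, and by the size of the interval if $u=U$.
\end{proof}

\paragraph{Cuts for long windows.}
For every scale $\Delta$ and every $\Sigma\subseteq[K]$, choose a uniformly random residue modulo $B$, and select the periods whose index has this residue. For $\Sigma=\emptyset$ there are no periods. Create $\Delta$ cuts. For $0\le i<\Delta$, cut number $i$ consists of $A_{\Delta+i}$, of $E_{\Delta+i}$, and of the sets $L_y$, where $y$ ranges over the $(i+1)$-st marks of all runs of all selected periods.

\paragraph{Cuts for short windows.}
The \emph{values} of a layer are the finite values of $g^-$ and $g^+$ on its vertices. They are less than $W$. For a layer $y$, let
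\[
\Lambda(y)=\{W\}\cup\{2^{\lfloor\log g\rfloor}:g\text{ is a positive value of }y\},
\]
so that $|\Lambda(y)|\le2K+1$.

Let $\Delta\le\eta$ be scales. A layer is \emph{$(\Delta,\eta)$-clear} if none of its values lies in $[\Delta,4\eta)$. A zone $J$ of scale $\Delta$ is \emph{$\eta$-clear} if it contains such a layer. Whether or not $J$ is $\eta$-clear, let $y_J^-(\eta)$ be the last $(\Delta,\eta)$-clear layer in the earlier zones of its row, or $0$ if there is none. Let $y_J^+(\eta)$ be the first such layer in the later zones, or $m$ if there is none. Put $J^\eta=[y_J^-(\eta),y_J^+(\eta)]$. Then $J\subseteq J^\eta\subseteq J^{2\eta}$. For a fixed row and a fixed $\eta$, each step lies in $J^\eta$ for at most three $\eta$-clear zones $J$.

For every scale $\theta$ we create $\theta$ cuts, called the \emph{bins} of scale $\theta$, and fill them in three stages.
\begin{enumerate}
\item For every scale $\eta\ge\theta/2$, every bin of scale $\theta$ receives $E_r$ for a random level $r$ of scale $\eta$.
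\item Every tuple $\tau\in\T$ with home $y$ picks, for each $\theta\in\Lambda(y)$, an independent uniformly random bin of scale $\theta$. It adds $L(\tau)$ to that bin.
\item Consider every scale $\Delta$, every zone $J$ of scale $\Delta$ with anchor $x$, and every $\tau\in\T(x,\Delta)$ whose home $y$ is in $J$. Let $S(\tau,\Delta)$ be the bin that $\tau$ picked for the smallest $\theta\in\Lambda(y)$ with $\theta\ge\Delta$. Add to this bin
\begin{enumerate}
\item the edges of $A_r$ inside $J$, for a random level $r$ of scale $\Delta$, and
\item for each scale $\eta\ge\Delta$ such that $J$ is $\eta$-clear, the edges of $E_r$ inside $J^\eta$, for a random level $r$ of scale $\eta$.
\end{enumerate}
\end{enumerate}
The random multiset of Lemma~\ref{lem:key} consists of the cuts for long windows and all the bins.

\subsection{Analysis}\label{sec:analysis}
We prove the two items of Lemma~\ref{lem:key} in turn.

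\begin{lemma}
Every edge lies in at most $2^{2^{O(K^2)}}\log\log m$ cuts in expectation.
\end{lemma}
\begin{proof}
Recall that an edge lies in at most $K$ sets $L_y$, in at most $K2^{K+1}$ sets $A_r$, and in at most two sets $E_r$. Each $r$ belongs to exactly one scale.

Consider first the cuts for long windows. Each $A_r$ and each $E_r$ is used at most $2^K$ times. For each of the at most $2^KB$ choices of $(\Delta,\Sigma)$, a set $L_y$ is used at most once, and only with probability $1/B$. So it is used at most $2^K$ times in expectation.

Now consider the bins. In Stage~1, a set $E_r$ with $r$ of scale $\eta$ is used at most $\sum_{\theta\le2\eta}\theta/\eta\le4$ times in expectation. In Stage~2, each $L_y$ is used at most $C_0(2K+1)$ times.

In Stage~3(a), fix an edge of $A_r$ with $r$ of scale $\Delta$. It lies in at most $R$ zones of that scale. Each zone has at most $C_0\Delta$ tuples, and each of them draws $r$ with probability $1/\Delta$. This contributes at most $RC_0$. In Stage~3(b), an edge of $E_r$ with $r$ of scale $\eta$ receives at most
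\[
\sum_{\Delta\le\eta}3R\cdot C_0\Delta\cdot\frac1\eta\le6RC_0 .
\]
The lemma follows, since $R=2^{O(K)}\log\log m$.
\end{proof}

The next lemma handles the paths that lie outside the window.

\begin{lemma}\label{lem:outside}
Let $\Delta$, $J$ and $\tau$ be as in Stage~3, and let $S=S(\tau,\Delta)$. If a path from $o$ to a vertex $v$ in a layer of $J$ avoids $S$, then $g^-(v)<2\Delta$. If a path from such a vertex $v$ to $o'$ avoids $S$, then $g^+(v)<2\Delta$.
\end{lemma}
\begin{proof}
By symmetry it suffices to prove the first statement. Suppose that $g^-(v)\ge2\Delta$. We show by induction that, for $\eta=\Delta,2\Delta,4\Delta,\dots$,
\begin{center}
the path has a vertex with $g^-\ge2\eta$ in layer $y_J^-(\eta)$ or later.
\end{center}
This is a contradiction, since $g^-<W$ on the whole path. The statement holds for $\eta=\Delta$. Assume that it holds for $\eta$.

Suppose that $J$ is not $\eta$-clear. Then the home of $\tau$ has a value in $[\Delta,4\eta)$, so the bin $S$ has scale $\theta\le2\eta$. By Stage~1, it contains all of $E_r$ for some $r<2\eta$. But the path goes from $g^-=0$ to $g^-\ge2\eta$, so it meets $E_r$. This is impossible.

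Hence $J$ is $\eta$-clear. By Stage~3(b), $S$ contains the edges of $E_r$ inside $J^\eta$ for some $r\in[\eta,2\eta)$. So the vertex of the path in layer $y_J^-(\eta)$ has $g^->r\ge\Delta$. In particular, this vertex is not $o$, and its layer is $(\Delta,\eta)$-clear. It follows that the vertex has $g^-\ge4\eta$. As $y_J^-(2\eta)\le y_J^-(\eta)$, the statement holds for $2\eta$.
\end{proof}

\begin{lemma}
For every window $I$ and scale $\Delta$, in expectation at least $\Delta/2$ cuts control $I$ within $C_0(C_0+4^{K+1})\Delta$.
\end{lemma}
\begin{proof}
Suppose that $I$ is long, and consider any of the $\Delta$ cuts created for $(\Delta,\Sigma(I))$. If $\Sigma(I)\ne\emptyset$, then $I$ contains a selected period. In either case, the set of marks used by the cut $(1,\Delta)$-fits $I$. The cut also contains $A_r$ and $E_r$ for some $r<2\Delta$. Lemma~\ref{lem:fit} handles the paths across $I$, and $E_r$ handles the paths from $o$ and the paths to $o'$. So all $\Delta$ cuts control $I$.

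Suppose that $I$ is short. By Observation~\ref{obs:zone}, it lies in a zone $J$ of scale $\Delta$ and contains its anchor $x$. Lemma~\ref{lem:tuples} gives $\Delta$ tuples $\tau\in\T(x,\Delta)$ that have their home in $I$ and $(C_0,C_0\Delta)$-fit $I$. Each bin $S(\tau,\Delta)$ contains $L(\tau)$, and the edges of $A_r$ inside $I$ for some $r<2\Delta$. By Lemmas~\ref{lem:fit} and~\ref{lem:outside}, it controls $I$. Each of these $\Delta$ tuples picked its bin independently and uniformly among at least $\Delta$ bins. So the expected number of distinct bins is at least $\sum_{i=0}^{\Delta-1}(1-i/\Delta)\ge\Delta/2$.
\end{proof}

This completes the proofs of Lemma~\ref{lem:key} and Theorem~\ref{thm:upper}.

\section{Lower Bounds for Structured Digraphs}
In each instance below we exhibit lengths with a small LP ratio, and show that $\dem(S)\le c(S)$ for every cut $S$. A \emph{free} edge has length $0$ and capacity equal to the total demand. Cuts containing a free edge satisfy the inequality trivially, so we only consider the other cuts. The constructions exist for a sequence of sizes that is dense enough to give the stated bounds for all $n$, by adding isolated vertices.

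The first two instances use the dyadic intervals of a path with $2^H$ edges. Given a set $R$ of its edges, call a dyadic interval \emph{branching} if both of its halves contain an edge of $R$. There are at most $|R|$ branching intervals.

\subsection{Series-parallel digraphs}
\begin{proof}[Proof of Theorem~\ref{thm:tw}(a)]
Take a path with $N=2^H$ edges, and replace each edge by two opposite edges of capacity $1$ and length $1$. For every dyadic interval $v$ with at least two edges, add a vertex $t_v$ and free edges from both ends of $v$ to $t_v$. Put a unit demand from the midpoint of $v$ to $t_v$. There are $2N$ vertices. The underlying graph is a path with non-crossing chords, each subdivided once.

The pair of $v$ is at distance $|v|/2$. These distances sum to $HN/2$, and $\sum_ec(e)w(e)=2N$. So $\mathsf{LP}\le4/H$. A cut $S$ separates the pair of $v$ only if it has an edge in each half of $v$. Hence $\dem(S)\le|S|=c(S)$, and the gap is at least $H/4$.
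\end{proof}

Since treewidth two admits quasipartitions with constant $\beta$~\cite{SSS19}, this also shows that the factor $\log n$ in the reduction of~\cite{MSS18} is necessary.

\subsection{Pathwidth three}
\begin{proof}[Proof of Theorem~\ref{thm:pw}]
Let $L\ge1$, $J=2^{L-1}$ and $N=2^{JL}$. Take a directed path with $N$ edges, each of length $1$ and capacity $J$, and two more vertices $z_1,z_2$. For $0\le j<J$, a \emph{$j$-block} is a dyadic interval with $\Delta_j=2^{jL}$ edges. For each $j$-block $x$, add vertices $s_x,t_x$ and the following edges:
\begin{itemize}\setlength{\itemsep}{0pt}
\item free edges from $s_x$ to the first vertex of $x$, and from the last vertex of $x$ to $t_x$;
\item free edges $s_x\to z_2$ and $z_1\to t_x$;
\item two \emph{private} edges $s_x\to z_1$ and $z_2\to t_x$, each of length $\Delta_j$ and capacity $1$.
\end{itemize}
The digraph is acyclic and has at most $5N+3$ vertices. Deleting $z_1,z_2$ leaves a caterpillar, so the pathwidth is at most three.

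Every dyadic interval $v$ with at least two edges has size $2^i\Delta_j$ for a unique pair with $1\le i\le L$ and $0\le j<J$. Match the $j$-blocks of its left half, in order, with those of its right half. For each matched pair $(x,x')$, put a unit demand on $(s_x,t_{x'})$. Thus $v$ creates at most $J$ demands.

There are exactly three $s_x$-$t_{x'}$ paths: through $z_1$, through $z_2$, and along the path inside $v$. Each has length at least $\Delta_j$. Each pair $(i,j)$ contributes $N/(2\Delta_j)$ demands, so their distances sum to at least $JLN/2$. Moreover $\sum_ec(e)w(e)=JN+2JN$. Hence $\mathsf{LP}\le6/L$.

Consider a cut $S$. Let $R$ be its set of path edges, and let $X$ be the set of blocks with a private edge in $S$. If $S$ separates the demand $(x,x')$ of an interval $v$, then $x,x'\in X$ and $v$ contains an edge of $R$. Branching intervals account for at most $J|R|$ such demands.

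If $v$ is not branching, exactly one of its halves avoids $R$. Charge the demand to whichever of $x,x'$ lies in that half. The half is the maximal dyadic interval that contains the charged block and avoids $R$. So the block determines $v$ and the demand, and is charged at most once. Altogether
\[
\dem(S)\le J|R|+|X|\le c(S).
\]
The gap is at least $L/6$, and $\log\log n\le L+\log L+O(1)$.
\end{proof}

\subsection{Apex-forests}
\begin{proof}[Proof of Theorem~\ref{thm:tw}(b)]
Let $q\ge2$, $h=q\lceil\log q\rceil\le q^2$, $m=2^h$ and $\kappa=3\log q+4$. For each sequence $\xi\in\{0,\dots,m-1\}^i$ with $0\le i<q$, create a \emph{spine} with vertices $p^\xi_0,\dots,p^\xi_m$ and \emph{mass} $\mu_\xi=m^{-i}$. Its edges $p^\xi_j\to p^\xi_{j+1}$ are free. Its \emph{up-edges} $p^\xi_{j+1}\to p^\xi_j$ have length $1$ and capacity $\kappa\mu_\xi/m$. The sequences of length $q$ are vertices, called \emph{leaves}. For $j<m$, add a free edge from $p_j^\xi$ to $p_0^{\xi j}$, or to the leaf $\xi j$ if $i=q-1$.

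Add a vertex $z$, with a free edge from every spine vertex to $z$. For every leaf $x$ and every $\Delta\in\{1,2,4,\dots,m/2\}$, add a vertex $t_{x,\Delta}$, a free edge $x\to t_{x,\Delta}$, and an \emph{apex edge} $z\to t_{x,\Delta}$ of length $\Delta$ and capacity $m^{-q}/\Delta$. Deleting $z$ leaves a tree, and $\log n=O(q^2\log q)$.

Partition the indices $0,\dots,m-1$ of each spine into aligned \emph{$\Delta$-blocks} $[a,a+\Delta)$. Fix a leaf $x=(j_1,\dots,j_q)$, a value $\Delta$ and a level $i\in[q]$. Let $\xi=(j_1,\dots,j_{i-1})$, and let $[a,a+\Delta)$ be the $\Delta$-block of the spine $\xi$ that contains $j_i$. Put demand $m^{-q}/\Delta$ on the pair $(p^\xi_{a+\Delta},t_{x,\Delta})$. Its distance is $a+\Delta-j_i$, whose average over $x$ is at least $\Delta/2$. Hence
\[
\mathsf{LP}\le\frac{h+\kappa q}{qh/2}=O(1/q).
\]

Consider a cut $S$ with $r_\xi$ up-edges on the spine $\xi$, and put $\rho=\sum_\xi\mu_\xi r_\xi/m$. Its up-edges have total capacity $\kappa\rho$. Let $c_0$ be the capacity of its apex edges. A block is \emph{hit} if $S$ contains $p^\xi_{j+1}\to p^\xi_j$ for some $j$ in the block. A demand is separated only if its block is hit and its apex edge is in $S$.

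Let $b_{\xi,\Delta}\le\min\{r_\xi,m/\Delta\}$ be the number of hit $\Delta$-blocks on $\xi$. The demands of these blocks sum to $\mu_\xi b_{\xi,\Delta}/m$. Call $(\xi,\Delta)$ \emph{dense} if $b_{\xi,\Delta}>q^{-3}m/\Delta$, and \emph{sparse} otherwise.

If $(\xi,\Delta)$ is dense, then $m/\Delta<q^3r_\xi$. For a fixed $\xi$, the values $\Delta$ with $m/\Delta\le r_\xi$ contribute at most $2r_\xi$ to $\sum_\Delta b_{\xi,\Delta}$. There are at most $3\log q+1$ other dense values. So the dense pairs account for separated demand at most $(3\log q+3)\rho$.

For the sparse pairs, choose a leaf $x$ uniformly at random. Let $Y_\Delta$ count the levels at which the $\Delta$-block of $x$ is hit and $(\xi,\Delta)$ is sparse. Then $\E Y_\Delta\le\Delta\rho$. Conditioned on the earlier coordinates of $x$, a level is counted with probability at most $q^{-3}$. So $\E\binom{Y_\Delta}2\le q^{-2}\,\E Y_\Delta$. Using $Y\le1+\binom Y2$, the sparse pairs account for separated demand at most
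\[
\sum_\Delta\frac1\Delta\,\E\big[\mathbf 1[z\,t_{x,\Delta}\in S]\cdot Y_\Delta\big]\le c_0+\frac{h\rho}{q^2}\le c_0+\rho .
\]
Thus $\dem(S)\le c_0+\kappa\rho=c(S)$, and the gap is $\Omega(q)=\Omega(\sqrt{\log n/\log\log n})$.
\end{proof}

\subsection{The dichotomy}
We use the following theorem, conjectured by Seymour and proved independently by Dang and Thomas~\cite{DT17} and by Huynh, Joret, Micek and Wood~\cite{HJMW20}. \emph{For every apex-forest $H_1$ and outerplanar graph $H_2$ there is an integer $p$ such that every 2-connected graph of pathwidth at least $p$ contains $H_1$ or $H_2$ as a minor.}

\begin{proof}[Proof of Theorem~\ref{thm:dich}]
Suppose that the 2-connected members of $\mathcal F$ have pathwidth at most $k$. Subdividing edges increases pathwidth by at most two, so every block of our digraph has pathwidth at most $k+2$. Add up the cut systems that Lemma~\ref{lem:system} gives for the blocks. All simple $s$-$t$ paths traverse the same sequence of blocks, through the same cut vertices. Hence $d_w(s,t)$ is the sum of the entry-to-exit distances in these blocks, and a cut that separates one such entry from its exit separates $(s,t)$. The sum therefore has distortion $O(\log\log n)$, and Observation~\ref{obs:gap} applies.

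Otherwise, by the quoted theorem, $\mathcal F$ contains all apex-forests or all outerplanar graphs. The lower bound then follows from Theorem~\ref{thm:tw}.
\end{proof}

\end{document}
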